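\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[equation]{Problem}
\newtheorem{defn}[equation]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fD}{\mathfrak D}\newcommand{\fS}{\mathfrak S}
\newcommand{\fU}{\mathfrak U}\newcommand{\fX}{\mathfrak X}
\DeclareMathOperator{\conv}{conv}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Spec}{Spec}

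\title{\bf The Bochner Problem in Several Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Bochner problem in several variables asks for the measures on $\R^d$ whose orthogonal polynomials are eigenfunctions of a second order differential operator. We solve it in every dimension for compactly supported measures and semi-elliptic operators, under the assumption that the quadratic part of the eigenvalue, as a function of the leading exponent, is nondegenerate. Nothing is assumed about the boundary of the support, the curvature, or the presence of symmetries. We prove that every solution has a Weyl group and a completely integrable geodesic flow. The solutions are classified by root systems equipped with a multiset of linear forms satisfying three explicit combinatorial conditions, and each such datum gives a domain, an operator and a family of weights. The empty multiset gives the Jacobi polynomials of Heckman and Opdam. The proof passes from the recurrence relations to their classical limit, which is identified by a study of the divisors on a Galois cover of the cotangent bundle.
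\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{An overview of the results}
Bochner \cite{Bo} determined the orthogonal polynomials on the line which are eigenfunctions of a second order differential operator. For positive measures they are those of Hermite, Laguerre and Jacobi, and only the last family lives on a compact set. The theorem can be generalized in three directions. Raising the order of the operator gives Krall's problem, recently solved by Castillo and Shapiro \cite{CS}. Allowing matrix values gives the matrix Bochner problem. There Casper and Yakimov \cite{CY} showed, under a positivity condition, that the solutions with a full algebra of eigenoperators are Darboux transformations of sums of classical ones. The third direction is the subject of this paper.

\begin{prob}[Bochner problem in several variables]\label{prob}
Classify the measures on $\R^d$ whose orthogonal polynomials are eigenfunctions of a second order differential operator.
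\end{prob}

For $d=2$ much is known. Krall and Sheffer \cite{KS} treated eigenvalues depending only on the total degree, and Koornwinder \cite{Ko} described seven classes of analogues of the Jacobi polynomials. Bakry, Orevkov and Zani \cite{BOZ} and Orevkov \cite{O1} classified the bounded planar solutions for the usual and for weighted degrees. They used the Pl\"ucker formulas for the boundary curve, and it is remarked in \cite{BOZ} that higher dimensions seem out of reach of these methods. For $d\ge3$ there are important examples, above all the Jacobi polynomials of root systems \cite{HO}, and new ones continue to appear \cite{Ku,Xu}. The classification results in the literature concern special boundaries: those of maximal degree \cite{S1,S2}, and those containing a tangent developable surface \cite{O2}.

We now state our setting. Fix an involution $i\mapsto i^*$ of $\{1,\dots,d\}$ and put $V=\{x\in\C^d:\bar x_i=x_{i^*}\}\cong\R^d$. Complex coordinates are needed already for the disk and the deltoid. A linear form $w$ with positive coefficients assigns the degree $w(\nu)$ to the monomial $x^\nu$. An operator
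\[
\fD=-\sum_{i,j}g^{ij}(x)\partial_i\partial_j-\sum_i b^i(x)\partial_i
\]
with polynomial coefficients is \textbf{triangular} if
\[
\fD x^\nu=\lambda(\nu)x^\nu+\text{monomials of lower degree}.
\]
This property survives a small change of $w$, so we take $w$ generic. Operators preserving a monomial order such as the graded lexicographic one are triangular for a suitable $w$. The function $\lambda$ is a polynomial of degree at most two, and we denote its quadratic part by $c$.

\begin{defn}
A \textbf{Bochner pair} $(\mu,\fD)$ consists of a compactly supported finite positive measure $\mu$ on $V$, not carried by an algebraic hypersurface, and a triangular operator $\fD$ which is real on $V$ and symmetric on polynomials in $L^2(\mu)$, with $g\ge0$ on $\supp\mu$. The pair is \textbf{nondegenerate} if $c$ is nondegenerate.
\end{defn}

Symmetry says exactly that the monic orthogonal polynomials $P_\nu=x^\nu+\cdots$ satisfy $\fD P_\nu=\lambda(\nu)P_\nu$ with $\lambda$ real. The answer is expressed in terms of the following objects. Put $\Lambda=\Z^d$ and $C=\R^d_{\ge0}$.

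\begin{defn}\label{datum}
A \textbf{datum} $(R,\Phi,\Sigma,m)$ consists of
\begin{itemize}
\item a reduced root system $R\subset\Lambda^*$, not necessarily spanning, with coroots in $\Lambda$ and Weyl group $W$;
\item a $W$-stable subset $\Phi\subset R$ such that the roots outside $\Phi$ are primitive in $\Lambda^*$;
\item a finite set $\Sigma\subset\Lambda^*$ of primitive forms, none proportional to a root, with multiplicities $m_\ell\in\Z_{>0}$, both invariant under $W$ and $-1$.
\end{itemize}
The datum is \textbf{balanced} if the following three conditions hold, where the subscript $+$ selects the forms that are nonnegative on $C$.
\begin{enumerate}[(D1)]
\item $C$ is a closed chamber of the arrangement defined by $R\cup\Sigma$.
\item $\sum_{\ell\in\Sigma_+}m_\ell\,\ell=2\sum_{\alpha\in\Phi_+}\alpha$.
\item If $\alpha,\beta\in R$ are orthogonal, then $\sum m_\ell|\ell(\alpha^\vee)|$, taken over the $\ell\in\Sigma_+$ in the span of $\alpha$ and $\beta$, is divisible by $4$.
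\end{enumerate}
\end{defn}

Call an irreducible polynomial $F$ \textbf{conormal} for $g$ if it divides $\sum_jg^{ij}\partial_jF$ for all $i$. Such a polynomial divides $\det g$. In Section \ref{standard} we attach to a balanced datum a set $B\subset V$, and to each $W$-invariant quadratic form $c$ a polynomial cometric $g$, by explicit formulas. Our main result is the following.

\begin{thm}[Classification Theorem]\label{main}\
\begin{enumerate}[(a)]
\item Take a balanced datum and a nondegenerate $W$-invariant real quadratic form $c$ which is nonnegative on $C$. Let $F_1,\dots,F_r$ be the conormal polynomials of $g$. Then $B$ is the closure of one bounded component $\Omega$ of $V\setminus\{F_1\cdots F_r=0\}$. For every positive integrable function on $\Omega$ of the form $\rho=\mathrm{const}\cdot F_1^{a_1}\cdots F_r^{a_r}$, the formulas
\[
\mu=\rho\,1_\Omega\,dx,\qquad \fD=-\rho^{-1}\sum_{i,j}\partial_i\,\rho\,g^{ij}\partial_j
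\]
define a nondegenerate Bochner pair.
\item Every nondegenerate Bochner pair is obtained in this way from exactly one balanced datum, up to a change of variables $x_i\mapsto\mathrm{const}\cdot x_i+(\text{lower terms})$.
\end{enumerate}
\end{thm}

The proof shows that several features of the classical families follow from the differential equation alone. For a balanced datum and $\gamma\in\Lambda$ put
\begin{equation}\label{h}
h^\gamma(z)=\prod_{\ell\in\Sigma_+}\ell(z)^{m_\ell\ell(\gamma)}\prod_{\alpha\in\Phi_+}\alpha(z)^{-2\alpha(\gamma)}.
\end{equation}

\begin{thm}\label{structure}
Let $(\mu,\fD)$ be a nondegenerate Bochner pair.
\begin{enumerate}[(a)]
\item There are finitely many rational functions $a_{i\gamma}$ such that $x_iP_\nu=\sum_\gamma a_{i\gamma}(\nu)P_{\nu+\gamma}$ for all large $\nu$ with direction close to $u$, for every $u$ in a dense subset of $C$.
\item After scaling the variables, $\|P_{\nu+\gamma}\|^2/\|P_\nu\|^2\to h^\gamma(u)$ as $\nu\to\infty$ in such a direction $u$.
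\item The geodesic flow of $g$ has a Poisson commutative algebra of polynomial first integrals isomorphic to $\C[z_1,\dots,z_d]^W$. In particular it is completely integrable.
\item The limits in (b) are independent of $u$ if and only if the pair is that of the Heckman--Opdam Jacobi polynomials of a root system, possibly nonreduced.
\end{enumerate}
\end{thm}

Let us comment on the hypothesis. Nondegeneracy says that $\fD$ sees all $d$ indices of $P_\nu$ to leading order, and it plays the role that fullness plays in \cite{CY}. It is needed for only one operator attached to $\mu$. It holds for the Heckman--Opdam polynomials. It also holds for the classical weights on the ball and the simplex, by taking a generic combination of their commuting second order operators. Some such hypothesis is natural, because the quotient of a sphere by any compact linear group with a polynomial ring of invariants and no fixed vectors gives a Bochner pair with $c$ of rank one. We do not treat degenerate $c$ or unbounded supports, and we do not quantize the integrals in Theorem \ref{structure}(c).

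\subsection{From orthogonal polynomials to symplectic geometry}
As in the study of Fourier algebras in \cite{CY}, our starting point is that the adjoint forces differential operators to become difference operators of finite width. The symbols of the recurrence relations are Laurent polynomials $X_i(z,t)$. They map a $2d$-dimensional phase space to $T^*\C^d$ and linearize the geodesic flow. We show that this map is a Galois cover, and its Galois group is the Weyl group. The divisors of the cover then determine the datum.

Several ideas come from elsewhere. The Pearson equation, the conormality of the boundary and the product weights are taken from \cite{BOZ}. Obtaining a Weyl group from a flow on a cotangent bundle goes back to Knop \cite{Kn}. The algebras in Section \ref{algebra} are variants of the coordinate rings of Coulomb branches \cite{BFN}. We define them by the affine blow-ups of \cite{BFM} and a gluing in the manner of Teleman \cite{Te}, and construct their elements by Demazure operators along paths, as Webster does \cite{We}. Condition (D3) resembles the anomaly condition of \cite{BDFRT}. Since $\Sigma$ need not be the set of weights of a representation, we prove everything that we use about these algebras.

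\subsection{Notation}
Gothic letters denote operators and calligraphic letters denote algebras. The standard basis of $\Lambda$ is $e_1,\dots,e_d$, and $c$ also denotes the bilinear form with $c(\nu)=c(\nu,\nu)$. A linear form $\ell$ is identified with the function $\ell(z)$ on $\C^d=\Lambda\otimes\C$. For an irreducible hypersurface $Z\subset\C^d$ we write $\cO_Z\subset\C(z)$ for its local ring. The leading term of a Laurent polynomial is the one whose exponent maximizes $w$. Genericity of $w$ means that both $w$ and $c^{-1}w$ have coordinates linearly independent over $\mathbb Q$.

\section{Background}
\subsection{The Pearson equation}
Since $2g^{ij}=x_i\fD x_j+x_j\fD x_i-\fD(x_ix_j)$, a triangular operator has
\begin{equation}\label{gtop}
g^{ij}=-c(e_i,e_j)x_ix_j+\text{lower terms}.
\end{equation}
Thus $\det g\not\equiv0$ when $c$ is nondegenerate. A real operator is symmetric if and only if $\int f\,\fD f'\,d\mu=\int g(df,df')\,d\mu$ for all polynomials $f,f'$. For compactly supported $\mu$ this is equivalent to the distributional equations
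\begin{equation}\label{pearson}
\sum_j\partial_j(g^{ij}\mu)=b^i\mu .
\end{equation}

\begin{lem}\label{unique}
Let $(\mu,\fD)$ be a nondegenerate Bochner pair, and let $\theta$ be the rational $1$-form with $(g\theta)^i=b^i-\sum_j\partial_jg^{ij}$.
\begin{enumerate}[(a)]
\item On each component of $V\setminus\{\det g=0\}$, the measure $\mu$ either vanishes or has a smooth positive density $\rho$ with $d\log\rho=\theta$. The second case occurs, so $\theta$ is closed.
\item We have $\lambda(\nu)\ne0$ for $\nu\ne0$. Every compactly supported measure satisfying \eqref{pearson} is a multiple of $\mu$.
\end{enumerate}
\end{lem}
\begin{proof}
Where $\det g\neq0$, equation \eqref{pearson} reads $\partial_j\mu=\theta_j\mu$, and $\mu$ is not carried by $\det g=0$. This gives (a). If $\fD P=0$, then $\int g(dP,d\bar P)\,d\mu=0$, so $P$ is constant by (a). Hence $\C[x]=\C\oplus\fD\C[x]$. A solution of \eqref{pearson} annihilates the second summand, so its moments are determined up to a factor.
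\end{proof}

\begin{lem}[cf.\ \cite{BOZ}]\label{weights}
Let $g$ be a real polynomial cometric satisfying \eqref{gtop} with $c$ nondegenerate. Let $F=F_1\cdots F_r$ be the product of its conormal polynomials and $\Omega$ a bounded component of $V\setminus\{F=0\}$. If $\rho$ is smooth, positive and integrable on $\Omega$ and $g\,d\log\rho$ is polynomial, then $\rho1_\Omega\,dx$ satisfies \eqref{pearson} for $\fD=-\rho^{-1}\sum\partial_i\rho g^{ij}\partial_j$. If moreover $g\ge0$ on $\Omega$ and $\rho=\prod F_j^{a_j}$, this is a nondegenerate Bochner pair.
\end{lem}
\begin{proof}
Normalize $F$ to be real. Let $\chi$ be smooth, equal to $0$ near $0$ and to $1$ outside $[-1,1]$. Integrate by parts with the cutoff $\chi(F/\epsilon)$. The error involves
\[
g\,d\chi(F/\epsilon)=\chi'(F/\epsilon)\,(F/\epsilon)\,g\,d\log F,
\]
which is bounded and tends to zero pointwise on $\Omega$. This proves \eqref{pearson}. The $i$th component of $g\,d\log F_j$ is a polynomial of degree at most $w(e_i)$, so $\fD$ is triangular in the last case.
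\end{proof}

\subsection{Laurent systems}
Let $\cR=\C(z_1,\dots,z_d)[t_1^{\pm1},\dots,t_d^{\pm1}]$ and let $\cQ$ be its field of fractions. Put $\deg z_i=1$ and $\deg t_i=0$. The symplectic form $\omega=\sum dz_i\wedge d\log t_i$ gives the Poisson bracket $\{f(z),t^\gamma\}=(\partial_\gamma f)t^\gamma$. A substitution $t^\gamma\mapsto t^\gamma\ell^{k\ell(\gamma)}$ preserves $\omega$. For a nondegenerate real form $c$ put $H=c(z)$ and $\xi=\{H,\cdot\}$, so that $\xi t^\gamma=2c(z,\gamma)t^\gamma$.

\begin{defn}
A \textbf{Laurent system} consists of Poisson commuting elements $X_1,\dots,X_d\in\cR$, homogeneous of degree zero, and an antilinear involution $*$ of $\cR$, with the following properties.
\begin{enumerate}[(i)]
\item The leading term of $X_i$ is a nonzero constant times $t_i$.
\item $g^{ij}:=-\frac12\{\{H,X_i\},X_j\}$ is a polynomial in $X_1,\dots,X_d$.
\item The involution fixes $z$ and sends $t^\gamma$ to $h^\gamma t^{-\gamma}$, where $h^\gamma\in\R(z)$ has degree zero and is nonnegative on $C$. Moreover $X_i^*=X_{i^*}$ and $(g^{ij})^*=g^{i^*j^*}$.
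\end{enumerate}
\end{defn}

By (i) the $X_i$ are algebraically independent and \eqref{gtop} holds. The Euler field $\sum z_i\partial_{z_i}$ is tangent to the fibers of $X$, which are Lagrangian. So there are $p_i\in\cQ$ of degree one with $\sum z_i\,d\log t_i=\sum p_i\,dX_i$. Then $(X,p)$ are canonical coordinates, and $\cQ$ is a finite extension of $\cK=\C(X,p)$. As $H$ has degree two, (ii) and (iii) give
\begin{equation}\label{mom}
H=-\sum g^{ij}p_ip_j,\qquad \xi X_i=-2\sum_j g^{ij}p_j,\qquad p_i^*=-p_{i^*}.
\end{equation}

\section{The algebra of a datum}\label{algebra}
In Sections \ref{pin} and \ref{lead} the datum need not be balanced. We fix a closed chamber $C'$ of its arrangement and use it to define positive forms. We write $\cR=\C(z)[\tau^{\pm1}]$, where $(z,\tau)$ are canonical coordinates like $(z,t)$.

\subsection{Actions of the Weyl group}\label{pin}
A \textbf{polarization} is a subset $\Pi\subset\Sigma$ containing one form from each pair $\pm\ell$. Put $\tau_\Pi^\gamma=\tau^\gamma\prod_{\ell\in\Sigma_+\setminus\Pi}\ell^{-m_\ell\ell(\gamma)}$. For two polarizations,
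\begin{equation}\label{change}
\tau_{\Pi'}^\gamma=\pm\,\tau_\Pi^\gamma\prod_{\ell\in\Pi\setminus\Pi'}\ell^{-m_\ell\ell(\gamma)},
\end{equation}
where the sign is a character of $\gamma$. A \textbf{lift} of $\sigma\in W$ is an automorphism of $\cR$ which acts as $\sigma$ on $\C(z)$ and sends $\tau_\Pi^\gamma$ to $\chi(\gamma)\tau_{\sigma\Pi}^{\sigma\gamma}$ for some character $\chi$. By \eqref{change} this notion does not depend on $\Pi$. Lifts preserve the bracket.

Every reflection $s_\alpha$ stabilizes some polarization $\Pi$, since no $\ell\in\Sigma$ is proportional to $\alpha$. A \textbf{pinning} of $\alpha$ is an element $u=a\,\tau_\Pi^{\alpha^\vee}$, with $a\in\C^\times$ and $\Pi$ stable under $s_\alpha$. It determines the lift
\[
\tau_\Pi^\gamma\mapsto\tau_\Pi^\gamma\,u^{-\alpha(\gamma)}
\]
of $s_\alpha$, an involution inverting $u$. We identify pinnings that agree modulo $\alpha$. If $\Pi$ and $\Pi'$ are both stable and $\gamma=\alpha^\vee$, the factors $\ell$ and $s_\alpha\ell$ in \eqref{change} cancel on the mirror $\ker\alpha$. So every pinning can be written with any stable $\Pi$, and the lift does not depend on this choice.

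A \textbf{pinned action} is an action of $W$ by lifts, together with pinnings $u_\alpha$ for $\alpha\in R$, such that $s_\alpha$ acts by the lift determined by $u_\alpha$ and $\sigma u_\alpha=u_{\sigma\alpha}$.

\begin{lem}\label{parity}
A pinned action exists if and only if (D3) holds. In that case any pinnings of the simple roots extend to a unique pinned action.
\end{lem}
\begin{proof}
Let $\alpha,\beta$ be orthogonal. Outside their span there is a polarization stable under both reflections. Inside the span, $\Sigma$ is a union of orbits $\{\pm a\alpha\pm b\beta\}$ with $a,b>0$. Complete the polarization to $\Pi$ by the forms $\pm a\alpha+b\beta$, and to $\Pi'$ by the forms $a\alpha\pm b\beta$. A lift of $s_\beta$ determined by a pinning fixes $\tau_{\Pi'}^{\alpha^\vee}$, and it changes the sign of $a\alpha-b\beta$ modulo $\alpha$. By \eqref{change} it multiplies every pinning of $\alpha$ by $(-1)^n$, where $2n$ is the sum in (D3). So (D3) is necessary.

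Assume (D3) and choose pinnings of the simple roots. Let $\alpha,\beta$ be simple and let $k$ be the order of $s_\alpha s_\beta$. Consider the alternating product $\cdots s_\alpha s_\beta$ of $k-1$ lifts.

If $k$ is even, this product is the lift determined by a pinning of a root orthogonal to $\alpha$, so it fixes $u_\alpha$. If $k=3$, the only involutions in $\langle s_\alpha,s_\beta\rangle$ are reflections, so this group stabilizes a polarization $\Pi$. After rescaling $\tau$ we have $u_\alpha=\tau_\Pi^{\alpha^\vee}$ and $u_\beta=\tau_\Pi^{\beta^\vee}$, and the product sends $u_\alpha$ to $u_\beta$. In both cases the braid relation follows, so $W$ acts.

It remains to see that $\sigma u_\alpha=u_{\sigma\alpha}$ when $\alpha$ and $\sigma\alpha$ are simple. If $\sigma\ne1$, choose a simple $\beta$ with $\sigma\beta<0$. Write $\sigma=\sigma'\sigma''$ with $\sigma''\in\langle s_\alpha,s_\beta\rangle$ and $\sigma'$ of minimal length. Then $\sigma''\ne1$ and $\sigma''\alpha$ is simple, so $\sigma''$ is the product just considered. We conclude by induction on the length.
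\end{proof}

\subsection{Leading terms}\label{lead}
Fix a pinned action. For $\ell\in\Sigma_+$ define two valuations of $\cR$ by
\[
v_\ell\Big(\sum a_\gamma\tau^\gamma\Big)=\min_\gamma\ord_\ell a_\gamma,\qquad
v_{-\ell}\Big(\sum a_\gamma\tau^\gamma\Big)=\min_\gamma\big(\ord_\ell a_\gamma+m_\ell\ell(\gamma)\big).
\]
For $\ell\in\Pi$ the $\tau_\Pi^\gamma$ are units at $v_\ell$. Hence $W$ permutes the $v_\ell$ as it permutes $\Sigma$. For an irreducible hypersurface $Z$ put
\[
\cB_Z=\begin{cases}
\cO_Z[\tau^{\pm1},(u_\alpha-1)/\alpha],& Z=\ker\alpha,\ \alpha\in\Phi,\\
\{f\in\cR: v_\ell(f)\ge0,\ v_{-\ell}(f)\ge0\},& Z=\ker\ell,\ \ell\in\Sigma,\\
\cO_Z[\tau^{\pm1}],&\text{otherwise,}
\end{cases}
\]
and define
\[
\cB=\bigcap_Z\cB_Z,\qquad \cA=\cB^W,\qquad y^\gamma=\tau^\gamma\prod_{\alpha\in\Phi_+}\alpha^{-\alpha(\gamma)}.
\]
For $Z=\ker\alpha$ with $\alpha\in\Phi$, one checks on generators that $s_\alpha$ acts trivially on $\cB_Z/\alpha\cB_Z$. Consequently
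\begin{equation}\label{even}
\text{every $s_\alpha$-invariant element of $\alpha^{-1}\cB_Z$ lies in $\cB_Z$.}
\end{equation}

\begin{prop}\label{leading}
Let $w$ be generic and positive on the positive coroots.
\begin{enumerate}[(a)]
\item The leading term of a nonzero $f\in\cA$ is $b(z)y^\nu$, where $\nu$ is dominant and $b$ is a polynomial divisible by every $\ell\in\Sigma_+$ with $\ell(\nu)<0$.
\item For every $\nu\in C'\cap\Lambda$ there is $f\in\cA$ with exponents in $\conv(W\nu)$ and leading term $y^\nu$.
\item $\cA$ is closed under the Poisson bracket.
\end{enumerate}
\end{prop}
\begin{proof}
(a) By invariance, $\nu$ is dominant, and the exponents of $f$ in $\nu+\Z\alpha^\vee$ lie between $s_\alpha\nu$ and $\nu$. Let $\alpha\in\Phi_+$. The ring $\cB_{\ker\alpha}$ is graded by $\Lambda/\Z\alpha^\vee$, and the component of $f$ in the class of $\nu$ has the form
\[
\tau^{s_\alpha\nu}\sum_{j=0}^{\alpha(\nu)}q_j(z)(u_\alpha-1)^j,\qquad \ord_\alpha q_j\ge-j.
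\]
So the coefficient of $\tau^\nu$ has a pole of order at most $\alpha(\nu)$ on $\ker\alpha$. The other local conditions give the rest.

(b) Write $[a]$ for the integer nearest to $a$. Let $\eta\in\R^d$ be such that no $\ell(\eta)$, $\ell\in\Sigma$, lies in $\frac12+\Z$. Define $\cB(\eta)$ like $\cB$, but with the conditions $v_{-\ell}\ge m_\ell[\ell(\eta)]$ for $\ell\in\Sigma_+$. Then $\tau^\gamma\cB(\eta)=\cB(\eta+\gamma)$. Also $s_\alpha\cB(\eta)=\phi\,\cB(s_\alpha\eta)$ for a product $\phi$ of powers of elements of $\Sigma$. Indeed, multiplication by $\ell$ shifts the bounds for $v_\ell$ and $v_{-\ell}$ together, and their difference depends equivariantly on $\ell$ and $\eta$.

Suppose that $\alpha\in\Phi_+$ and $\alpha(\eta)=k\in\Z$, and put $r=\phi^{-1}\tau^{k\alpha^\vee}$. The map $f\mapsto r\,s_\alpha(f)$ permutes the local conditions defining $\cB(\eta)$. Its square is multiplication by $r\,s_\alpha(r)\in\C(z)$, which is therefore constant. Rescale $r$ to make this constant $1$, and write $r=b(z)u_\alpha^k$. Then $b\,s_\alpha(b)=1$, so $b=\pm1$ on the mirror. Choose the sign of $r$ so that $b=1$ there. Then the operator
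\[
f\mapsto\big(f-r\,s_\alpha(f)\big)/\alpha
\]
preserves $\cB(\eta)$. Its second summand reflects exponents in the affine hyperplane $\alpha=k$.

Now move $\eta$ along the segment from $\nu$ to a small generic dominant point $\epsilon$. The spaces $\cB(\eta)$ increase from $\cB(\nu)$ to $\cB$. The segment crosses the hyperplanes $\alpha=k$, for $\alpha\in\Phi_+$ and $0<k<\alpha(\nu)$, one at a time and at points where $\cB(\eta)$ is defined. Start with $\tau^\nu\in\cB(\nu)$ and apply the above operator at each crossing. We obtain an element $f'\in\cB$.

Expand the product of these operators. The summand using no reflection is $y^\nu\delta$, where $\delta$ is the product of the $\alpha\in\Phi_+$ with $\alpha(\nu)>0$. Every other summand has an exponent joined to $\epsilon$ by a bent path of length $|\nu-\epsilon|$, in an invariant Euclidean norm. That exponent is therefore different from $\nu$.

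The hyperplane $\alpha=k$ passes through $\vartheta\nu$ with $\vartheta=k/\alpha(\nu)>0$. Its reflection preserves the polytope $\vartheta\nu+(1-\vartheta)\conv(W\nu)$. For small $\epsilon$ the values $\vartheta$ occur in weakly decreasing order, so these polytopes increase. All exponents of $f'$ lie in the last one, which meets $W\nu$ only in $\nu$.

By \eqref{even}, the sum $\sum_{\sigma\in W}\sigma(f'/\delta)$ lies in $\cA$. Its term with exponent $\nu$ is the sum of the $\sigma(y^\nu)$ over the stabilizer of $\nu$, which is generated by reflections. Such a reflection permutes the roots in $\Phi$ that are positive at $\nu$. It fixes $\tau^\nu$, because $\tau^\nu=\tau_\Pi^\nu$ for a stable $\Pi$ containing all $\ell$ with $\ell(\nu)>0$. So it fixes $y^\nu$, and (b) follows.

(c) If $Z=\ker\alpha$ with $\alpha\in\Phi$, then $\{\cB_Z,\cB_Z\}\subset\alpha^{-1}\cB_Z$, and \eqref{even} applies. The other $\cB_Z$ are closed under the bracket, since each $(z,\tau_\Pi)$ is a system of canonical coordinates.
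\end{proof}

Suppose that $\cR$ is graded, with $\deg z_i=1$ and all $\tau^\gamma$ homogeneous, and that $W$ preserves the grading. Then $\deg u_\alpha=0$, since $s_\alpha u_\alpha=u_\alpha^{-1}$. So $\cA$ is graded, and $f$ in (b) may be taken homogeneous.

\subsection{The standard Laurent system}\label{standard}
Let the datum be balanced, take $C'=C$, and identify $t$ with $y$. By (D2),
\[
\deg\tau_\Pi^\gamma=\tfrac12\sum_{\ell\in\Pi}m_\ell\ell(\gamma),
\]
so all lifts preserve degrees. Define $*$ by \eqref{h}. It reverses the bracket, because $\partial_\nu\log h^\gamma$ is symmetric in $\nu$ and $\gamma$.

We record a consequence of (D2). For $z\in C$ its left side equals the invariant function $\sum_{\Sigma_+}m_\ell|\ell(z)|$. Hence
\begin{equation}\label{vertex}
\text{an element of $\pm W$ which preserves $\Phi_+$ also preserves $\Sigma_+$.}
\end{equation}
In particular $-\sigma_0$, where $\sigma_0$ is the longest element, preserves $C$. We define $i^*$ by $e_{i^*}=-\sigma_0e_i$. Also, no wall of $C$ lies in the mirror of a root $\alpha\in\Phi$. Otherwise $s_\alpha$ would fix the left side of (D2) but not the right side.

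\begin{lem}\label{real}
A pinned action commutes with $*$ if and only if the pinnings $a\,\tau_\Pi^{\alpha^\vee}$ of the simple roots have $|a|=1$. In that case $*$ preserves $\cA$.
\end{lem}
\begin{proof}
We have
\[
(\tau_\Pi^\gamma)^*=(-1)^{n(\gamma)}\,\tau_\Pi^{-\gamma}\prod_{\ell\in\Pi}\ell^{m_\ell\ell(\gamma)},\qquad n=\sum_{\ell\in\Sigma_+\setminus\Pi}m_\ell\ell .
\]
Let $\alpha$ be simple and $\Pi$ stable under $s_\alpha$. Then $\sum_\Pi m_\ell\ell(\alpha^\vee)=0$, so (D2) gives $n(\alpha^\vee)=\sum_{\beta\in\Phi_+}\beta(\alpha^\vee)\in\{0,2\}$. Comparing $s_\alpha*$ with $*s_\alpha$ on $\tau_\Pi^\gamma$ now gives the first claim. If $|a|=1$, then $u_\alpha^*=u_\alpha^{-1}$ modulo $\alpha$, and by equivariance this holds for all roots. Finally $*$ interchanges $v_\ell$ and $v_{-\ell}$.
\end{proof}

The \textbf{standard action} is the one with $a=1$, for a fixed choice of stable polarizations. Since the simple coroots are independent, every action as in the lemma becomes standard after multiplying the $t_i$ by constants of modulus one.

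By Proposition \ref{leading}(a), $\cA$ has no nonzero elements of negative degree, and the leading term of an element of degree zero is a constant times $t^\nu$ with $\nu\in C$. By Proposition \ref{leading}(b) there are $X_i\in\cA$ of degree zero, with exponents in $\conv(We_i)$ and leading exponent $e_i$. We may arrange that $X_i^*=X_{i^*}$. Subtracting leading terms shows that the degree zero part of $\cA$ is
\[
\cA_0=\C[X_1,\dots,X_d].
\]
The bracket lowers degrees by one. So $\{X_i,X_j\}=0$, and for $W$-invariant $c$,
\[
g^{ij}=-\tfrac12\{\{H,X_i\},X_j\}\in\cA_0 .
\]
Thus for nondegenerate $c$ we have a Laurent system, for any generic $w$ that is positive on the $e_i$ and on the positive coroots. We call it \textbf{standard}. Every monomial $X^\nu$ in $g^{ij}$ has $\nu\in\conv(W(e_i+e_j))$. Finally put
\[
M=\{(z,t): z\in C^\circ,\ |t^\gamma|^2=h^\gamma(z)\text{ for all }\gamma\},\qquad B=\overline{X(M)}.
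\]
On $M$ the involution $*$ is complex conjugation, so $B\subset V$. The set $B$ does not depend on $c$.

\section{Bispectrality of Bochner pairs}
Throughout this section $(\mu,\fD)$ is a nondegenerate Bochner pair.

\subsection{A formal normal form}
Put $\zeta_i=x_i\partial_i$ and write $\fD=\lambda(\zeta)+\sum_\gamma x^{-\gamma}f_\gamma(\zeta)$. The sum is finite and $w(\gamma)>0$. Let $\Gamma$ be the monoid generated by these $\gamma$. It has finitely many elements with $w$ below any given bound.

Consider formal sums $\sum x^\gamma a_\gamma(\zeta)$, with $a_\gamma$ rational and $\gamma$ in finitely many translates of $-\Gamma$. They form an algebra, filtered by the degrees of the $a_\gamma$; we call this degree the order. We write symbols in the variables $(t,z)$ in place of $(x,\zeta)$. Commutators then induce the Poisson bracket.

Since $c$ is nondegenerate, $\lambda(\zeta)-\lambda(\zeta-\gamma)$ has degree exactly one for $\gamma\ne0$. A term $x^{-\gamma}f(\zeta)$ of order at most two is removed, up to terms with larger $w(\gamma)$, by conjugating with the exponential of
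\[
x^{-\gamma}f(\zeta)/\big(\lambda(\zeta)-\lambda(\zeta-\gamma)\big).
\]
This element has order at most one, so the conjugation preserves orders. By induction on $w(\gamma)$ we obtain $\fU=1+(\text{lower terms})$ such that
\[
\fU^{-1}\fD\,\fU=\lambda(\zeta),\qquad
\fX_i:=\fU^{-1}x_i\,\fU=\sum_{\gamma\in e_i-\Gamma}x^\gamma a_{i\gamma}(\zeta),\qquad \deg a_{i\gamma}\le0,\quad a_{ie_i}=1.
\]
All denominators are products of affine functions with linear parts $c(\cdot,\gamma)$, $\gamma\in\Lambda\setminus0$.

\subsection{Finite recurrence relations}
The eigenvalues of $\fD$ may have large multiplicities, so it is not evident that $\fU x^\nu$ approximates $P_\nu$. We first show that it does in generic directions.

Call $u\in C^\circ$ \textbf{generic} if the numbers $c(u,e_j)$ are independent over $\mathbb Q$ and $c(u,Ac^{-1}w)\ne0$ for every nonzero rational matrix $A$. This excludes countably many hyperplanes. We say that a property holds \textbf{along $u$} if it holds for all large $\nu\in\N^d$ in some open cone about $u$.

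\begin{lem}\label{isolate}
For generic $u$ and any $N>0$, the difference $P_\nu-\fU x^\nu$ has degree less than $w(\nu)-N$ along $u$. Here $\fU$ is truncated at that degree.
\end{lem}
\begin{proof}
Put $\nu_j=\nu-e_{j+1}-\dots-e_d$ for $0\le j\le d$. We claim that the following holds along $u$, for any fixed $N'$. If $\kappa_0,\dots,\kappa_d\in\N^d$ satisfy
\[
\lambda(\kappa_j)=\lambda(\nu_j),\qquad |\kappa_j-\kappa_{j-1}|\le N',\qquad |w(\kappa_0)-w(\nu)|\le N',
\]
then $\kappa_j=\nu_j$ for all $j$.

Suppose not. Take counterexamples with $\nu/n\to u$ and $\kappa_0/n\to u'$, where $n\to\infty$, and with constant steps $\kappa_j-\kappa_{j-1}=Ae_j$. In the limit, $c(u',Ae_j)=c(u,e_j)$ and $w(u')=w(u)$. The first relation makes $A$ invertible. Together they give $c(u,(A^{-1}-1)c^{-1}w)=0$, so $A=1$. The exact equalities of eigenvalues then give $c(\kappa_0-\nu_0,e_j)=0$ for all $j$. This contradiction proves the claim.

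We may assume $N>w(e_1+\dots+e_d)$. Call a polynomial negligible if its degree is less than $w(\nu)-N$. Let $G_\kappa$ be the projection of $x^\kappa$ to the eigenspace of $\lambda(\kappa)$. It is monic with exponents in $\kappa-\Gamma$. So $x_jG_\kappa$ is a combination of the $G_{\kappa'}$ with $\kappa'\in\kappa+e_j-\Gamma$. Let $\pi_j$ be the orthogonal projection to the eigenspace of $\lambda(\nu_j)$, and put
\[
\fS=\pi_dx_d\pi_{d-1}\cdots\pi_1x_1\pi_0,\qquad \fS^\dagger=\pi_0x_{1^*}\pi_1\cdots\pi_{d-1}x_{d^*}\pi_d .
\]
Let $w(\kappa)\le w(\nu)$, and expand $\fS G_\kappa$ and $\fS^\dagger G_\kappa$ one factor at a time. A chain of indices ending in a nonnegligible term has bounded steps, so the claim applies to it. Hence $\fS G_\kappa\equiv\delta_{\kappa\nu_0}G_\nu$ modulo negligible terms, and $\fS^\dagger G_\kappa$ is negligible for $\kappa\ne\nu$.

It follows that $\fS P_{\nu_0}\equiv G_\nu$, and that
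\[
\langle\fS P_{\nu_0},G_\kappa\rangle=\langle P_{\nu_0},\fS^\dagger G_\kappa\rangle=0\qquad\text{when }w(\kappa)<w(\nu).
\]
Thus $\fS P_{\nu_0}=P_\nu$ and $P_\nu\equiv G_\nu$. Finally, along $u$ the eigenvalue equation determines the nonnegligible coefficients of $G_\nu$ recursively, so they agree with those of $\fU x^\nu$.
\end{proof}

\begin{thm}\label{bispectral}
Only finitely many $a_{i\gamma}$ are nonzero, and $x_iP_\nu=\sum a_{i\gamma}(\nu)P_{\nu+\gamma}$ along every generic $u$. The symbols $X_i$ of order zero of the $\fX_i$ form a Laurent system with cometric $g$. Along generic $u$ we have $\|P_{\nu+\gamma}\|^2/\|P_\nu\|^2\to h^\gamma(u)$, and $X(u,t)\in\supp\mu$ whenever $|t^\gamma|^2=h^\gamma(u)$ for all $\gamma$.
\end{thm}
\begin{proof}
Let $N>w(e_{i^*})$. By Lemma \ref{isolate} and the identity $x_i\fU=\fU\fX_i$, the polynomial
\[
x_iP_\nu-\sum_{w(\gamma)\ge-N}a_{i\gamma}(\nu)P_{\nu+\gamma}
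\]
has degree less than $w(\nu)-N$ along $u$. But $x_iP_\nu$ is orthogonal to all polynomials of degree less than $w(\nu)-w(e_{i^*})$. So this polynomial vanishes, and $a_{i\gamma}(\nu)=0$ for $-N\le w(\gamma)<-w(e_{i^*})$. These $\nu$ are Zariski dense and $N$ is arbitrary, which proves the first assertion.

Since $x_{i^*}$ is the adjoint of $x_i$,
\begin{equation}\label{adj}
a_{i\gamma}(\nu)\,\|P_{\nu+\gamma}\|^2=\overline{a_{i^*,-\gamma}(\nu+\gamma)}\,\|P_\nu\|^2 .
\end{equation}
Taking $\gamma=e_i$ shows that $\|P_{\nu+e_i}\|^2/\|P_\nu\|^2$ is a positive rational function of degree at most zero. If one of these degrees were negative, $\|P_\nu\|$ would decay faster than any exponential on a lattice path following $u$. This is impossible. By Lemma \ref{unique}(a), $\mu$ dominates a multiple of Lebesgue measure on a ball. As $P_\nu$ is monic of total degree $O(|\nu|)$, this gives $\|P_\nu\|\ge e^{-O(|\nu|)}$.

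So the ratios of norms have limits $h^\gamma$ of degree zero, and \eqref{adj} becomes $X_i^*=X_{i^*}$. The other properties of a Laurent system follow from the reality of $\fD$ and from the symbols of the relations $[x_i,x_j]=0$ and $[[\fD,x_i],x_j]=-2g^{ij}$.

For a polynomial $f$, the recurrences show that $\int f|P_\nu|^2d\mu/\|P_\nu\|^2$ tends to the constant term of $f(X(u,t))$. This is its average over the torus $|t^\gamma|^2=h^\gamma(u)$. By the Weierstrass theorem the image of that torus lies in $\supp\mu$.
\end{proof}

\section{The algebraic structure of a Laurent system}
Fix an arbitrary Laurent system. In this section we recover a balanced datum from it.

\subsection{The Weyl group}
\begin{lem}\label{galois}
The extension $\cQ/\cK$ is Galois. Its group $W$ acts faithfully on $\Lambda$ and preserves $c$. Each $\sigma\in W$ preserves degrees, acts on $\C(z)$ through $\Lambda$, and sends $t^\gamma$ into $\C(z)t^{\sigma\gamma}$.
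\end{lem}
\begin{proof}
The derivation $\xi$ extends uniquely to an algebraic closure of $\cK$, so it commutes with every $\cK$-embedding $\sigma$ of $\cQ$. The terms of $X_i$ are eigenvectors of $\xi$. Their eigenvalues $2c(z,\gamma)$ are distinct and are annihilated by $\xi$. Such a decomposition into eigenvectors is unique, so $\sigma$ permutes the terms and their eigenvalues.

The terms include multiples of the $t_i$, and the eigenvalues span the $z_i$. Hence $\sigma\cQ=\cQ$, and $\sigma$ acts on the lattice of eigenvalues, which is a copy of $\Lambda$. It preserves $c$ because it fixes $H$. If it acts trivially on $\Lambda$, it fixes $z$ and every term, so it is the identity.
\end{proof}

Let $\cS$ be the integral closure of $\C[X,p]$ in $\cQ$. By a \textbf{divisor} we mean the valuation of a height one prime of $\cS$. For a primitive $\ell\in\Lambda^*$ and $k\in\Z$, the \textbf{chart of slope $k$} over $Z=\ker\ell$ has the coordinates $t'^\gamma=t^\gamma\ell^{-k\ell(\gamma)}$. Over any other hypersurface we use only $t'=t$. The Gauss valuation of a chart is $\sum a_\gamma t'^\gamma\mapsto\min\ord_Za_\gamma$.

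\begin{prop}\label{divisors}
We have $\C[z]\subset\cS$, and some divisor lies over each irreducible hypersurface $Z\subset\C^d$. Every divisor $v$ is of one of the following kinds.
\begin{enumerate}[(i)]
\item It is trivial on $\C(z)$ and nonnegative on $\cR$.
\item It is unramified over $\cK$ and is the Gauss valuation of a chart over some $Z$.
\item Its inertia group is generated by a reflection $s$. In a chart over the mirror of $s$, it is obtained by blowing up a component of the fixed locus of $s$.
\end{enumerate}
The group $W$ is generated by reflections, and each of its reflections occurs in (iii).
\end{prop}
\begin{proof}
Let $f$ be the leading term of $X_i$. Apply to $\xi^nX_i\in\C[X,p]$ the product of the operators $\xi-2c(z,\gamma)$ over the other exponents $\gamma$ of $X_i$. The result is $(2c(z,e_i))^nf$ times a nonzero factor independent of $n$. Its valuation at $v$ is bounded below independently of $n$. Hence $v(c(z,e_i))\ge0$ for all $v$, and $\C[z]\subset\cS$.

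Let $E\subset\Spec\cS$ be the prime divisor of $v$, let $q$ be a local equation, and let $e$ be the ramification index. The form $\omega=\sum dp_i\wedge dX_i$ is regular near the generic point of $E$, and its restriction to $E$ has rank $2d-2$. The form $\omega^d$ vanishes to order $e-1$ along $E$.

Define $\ell_v\in\Lambda^*$ by $\ell_v(\gamma)=v(t^\gamma)$, and write $t_i=q^{\ell_v(e_i)}\tilde t_i$. Then
\[
\omega=d\ell_v\wedge d\log q+\sum dz_i\wedge d\log\tilde t_i .
\]
Regularity forces $\ell_v(z)$ to be constant on $E$, and then the first summand restricts to zero on $E$. So the rank of $\omega|_E$ is at most twice the dimension of $z(E)$. Thus $z(E)$ is dense either in $\C^d$ or in a hypersurface $Z$.

In the first case $\ell_v=0$ and $e=1$, which is (i). An equation of a hypersurface is not a unit of $\cS$, since its norm is not constant. So every hypersurface has a divisor over it.

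In the second case the inertia group fixes $Z$ pointwise. It is therefore trivial or generated by a reflection with mirror $Z$. Only finitely many divisors have $\ell_v\ne0$, so these are stable under the scaling of $z$, and for them $Z=\ker\ell_v$.

Suppose that $Z=\ker\ell$ with $\ell$ primitive. The form $\omega^d$ is $\ell$ times a form with logarithmic poles, so $v(\ell)\le e$. If $e=2$, then $v(\ell)$ is odd because $s\ell=-\ell$. Hence $v(\ell)=1$ and $\ell_v=k\ell$ with $k\in\Z$.

So for every $Z$ there is a chart in which the $t'_i$ are units at $v$. The birational map $(z,t')$ to $\C^d\times(\C^\times)^d$ is defined at the generic point of $E$, and its Jacobian vanishes there to order $e-1$. If $e=1$, it is a local isomorphism, which is (ii).

For $e=2$ we use the following standard fact \cite[Lemmas 2.29 and 2.45]{KM}: a divisor of discrepancy one over a smooth variety is obtained by blowing up its center, which has codimension two. The reflection $s$ acts regularly on the chart near the generic point of $Z$, because it fixes $v$. It fixes the center pointwise, and its fixed locus has codimension two. This is (iii).

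Since $\C^{2d}$ is simply connected, purity of the branch locus shows that $W$ is generated by inertia groups. Finally, a generating set of reflections which is stable under conjugation contains all reflections. Indeed, a missing conjugacy class would define a nontrivial sign character equal to $1$ on the generators.
\end{proof}

\subsection{The datum of a Laurent system}
\begin{thm}\label{recover}
For every Laurent system there is a balanced datum with Weyl group $W$ such that, after multiplying the $t_i$ by constants, the action of $W$ and the involution $*$ are standard and $\C[X]=\cA_0$.
\end{thm}
\begin{proof}
\emph{Step 1: the datum.} Let $s$ be a reflection with mirror $\ker\ell$, where $\ell$ is primitive, and write $s\gamma=\gamma-\ell(\gamma)\ell^\vee$. The reflection acts on slopes over $\ker\ell$ by $j\mapsto2k-j$ for some $k$, and the ramified divisors over $\ker\ell$ have slope $k$. In their chart the fixed locus of $s$ is given by $\ell=0$ and $t'^{\ell^\vee}=b(z)$. It has at most two components, and it can have two only if $\ell^\vee\in2\Lambda$.

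Suppose that all divisors over the mirror are ramified. Put $\alpha=\ell$ if every component is blown up, and $\alpha=2\ell$ otherwise. The forms $\pm\alpha$ so obtained make up $\Phi$. For the other reflections put $\alpha=\ell$. This defines $R$.

Over any rational hyperplane $\ker\ell$, let $k_\ell^-\le k_\ell^+$ be the extreme slopes of the divisors. Let $\Sigma$ consist of the primitive $\ell$ with $k^-_\ell<k^+_\ell$, and put $m_\ell=k_\ell^+-k_\ell^-$. If $\ell\in\Sigma$, the extreme slopes are attained by unramified divisors. All these objects are $W$-invariant, and no element of $\Sigma$ is proportional to an element of $\Phi$.

Choose the positive roots by $w(\alpha^\vee)>0$. The leading exponent $e_i$ of the invariant $X_i$ is dominant. For $\ell\in\Sigma$, regularity of $X_i$ at the extreme divisors gives $k_\ell^\pm\ell(e_i)\ge0$, so $\ell$ has constant sign on $C$. Thus $C$ lies in a chamber $C'$ of $R\cup\Sigma$.

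\emph{Step 2: the algebra.} Put $\tau^\gamma=t^\gamma\prod\ell^{-k_\ell^-\ell(\gamma)}$, with one primitive $\ell$ for each rational hyperplane, taken positive on $C$ when it has constant sign. The product is finite. For $\ell\in\Sigma_+$ the two extreme divisors are then $v_\ell$ and $v_{-\ell}$.

Up to a constant, $\tau_\Pi^\gamma$ is the only element of $\C(z)t^\gamma$ which is a unit at the $v_\ell$ with $\ell\in\Pi$ and at all divisors over hypersurfaces not defined by $\Sigma$. Hence $W$ acts by lifts.

Let $\alpha$ be a root not proportional to an element of $\Sigma$, and let $\Pi$ be stable under $s_\alpha$. Then $s_\alpha\tau_\Pi^\gamma=\chi(\gamma)\tau_\Pi^{s_\alpha\gamma}$, so $\tau_\Pi^{\alpha(\gamma)\alpha^\vee}=\chi(\gamma)$ on the fixed locus. By the choice of $\alpha$, the function $\tau_\Pi^{\alpha^\vee}$ takes a single constant value on the centers of the ramified divisors. Dividing by this value gives a pinning $u_\alpha$, which determines the action of $s_\alpha$. These pinnings are equivariant.

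We claim that $\cS\cap\cR=\cB$. For $\alpha\in\Phi$, the ring $\cB_{\ker\alpha}$ is regular, it becomes $\cR$ when $\alpha$ is inverted, and its minimal primes over $\alpha$ are the divisors over $\ker\alpha$. Over any other hypersurface, regularity at the extreme Gauss valuations implies regularity at the intermediate ones and at their blow-ups. Divisors of kind (i) impose no condition. This proves the claim.

\emph{Step 3: the balance.} Apply Proposition \ref{leading} to the datum $(\Phi,\Phi,\Sigma,m)$ and the subgroup generated by the reflections in $\Phi$. By part (a), $t_i=b_i(z)y^{e_i}$ with $b_i$ a polynomial. By part (b), $\cS$ contains a nonzero homogeneous element of degree $\deg y^{e_i}=-\deg b_i$. But $\cS$ has no nonzero elements of negative degree, being integral over $\C[X,p]$. So the $b_i$ are constant, and we may take $y=t$.

By \eqref{mom}, the involution $*$ permutes the divisors. It reverses the order of the slopes over each rational hyperplane, so it interchanges $v_\ell$ and $v_{-\ell}$. Therefore $\tau^\gamma(\tau^\gamma)^*$ is a constant times $\prod_{\Sigma_+}\ell^{m_\ell\ell(\gamma)}$. The constant is positive, and after rescaling $t$ we obtain \eqref{h}. Since $h^\gamma$ has degree zero, (D2) holds.

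\emph{Step 4: the other conditions.} A simple reflection $s_\beta$ with $\beta\notin\Phi$ preserves $\Phi_+$. By the argument for \eqref{vertex} it preserves $\Sigma_+$, so $\beta\notin\Sigma$. By conjugation, no root is proportional to an element of $\Sigma$. Thus $(R,\Phi,\Sigma,m)$ is a datum. Step 2 gives it a pinned action, and Lemma \ref{parity} gives (D3).

Now $\cA=\C[X,p]\cap\cR$, so $\cA_0=\C[X]$. By Proposition \ref{leading}(b), every lattice point of $C'$ is the leading exponent of a polynomial in $X$. Hence $C'=C$, which is (D1). Finally $*$ normalizes $W$ and fixes $z$, so it commutes with $W$. By Lemma \ref{real} the action becomes standard after a further rescaling.
\end{proof}

\section{Consequences of the algebraic structure}
\subsection{The domain of orthogonality}
\begin{prop}\label{domain}
Consider the standard Laurent system of a balanced datum and a nondegenerate $W$-invariant real form $c$.
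\begin{enumerate}[(a)]
\item $g\ge0$ on $B$ if and only if $c\ge0$ on $C$.
\item $B$ is compact.
\item If $c\ge0$ on $C$, then $B$ is the closure of a single component $\Omega$ of $V\setminus\{F=0\}$, where $F$ is the product of the conormal polynomials.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Put $V'=V\setminus\{\det g=0\}$, and let $M'\subset M$ be its preimage, a dense open subset. By \eqref{mom}, $\eta=\sqrt{-1}\,p$ is a real covector on $M'$, and $g(\eta,\eta)=c(z)$. The map $\Psi=(X,\eta):M'\to T^*V'$ is a local diffeomorphism, because $(X,p)$ are canonical coordinates. We claim that the closure $Y$ of its image is a union of components of $T^*V'$. This implies (a).

Suppose that $\Psi(z_n,t_n)$ converges in $T^*V'$. The $z_n$ are bounded, since $z$ is integral over $\C[X,p]$. So we may assume that $z_n\to z\in C$. There are four cases.
\begin{itemize}
\item If $z\in C^\circ$, the limit lies in the open set $\Psi(M')$.
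\item Let $z$ be interior to a wall lying in a mirror. The root is not in $\Phi$, so $h$, $X$ and the reflection $s$ are regular near $z$. The torus bundle $M$ extends across the wall, and $s$ carries the other side into $M$ and preserves $\Psi$. So the limit is an interior point of $Y$.
\item Let $z$ be interior to a wall $\ker\ell$ with $\ell\in\Sigma$. On $M$, a term of $X_i$ with exponent $\gamma$ is $O(\ell^{m_\ell|\ell(\gamma)|/2})$. So the limit of $(X,\xi X)$ depends only on $z\in\ker\ell$ and on the $t^\gamma$ with $\ell(\gamma)=0$. By \eqref{mom} these limits lie in a semialgebraic set of dimension at most $2d-2$.
\item Let $z$ lie in a face of codimension at least two. By Proposition \ref{divisors}, the preimage in $\Spec\cS$ of the span of this face contains no divisor. So these limits lie in an algebraic set of codimension at least two.
\end{itemize}
Thus $Y$ is open and closed outside a closed semialgebraic set of codimension two. Such a set does not disconnect, and the claim follows.

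(b) We may choose $c$ freely. No $e_i$ is fixed by $W$. Otherwise all roots would vanish on $e_i$, by (D2) so would all of $\Sigma$, and this contradicts (D1). Take $c$ positive definite and very small on the $W$-fixed subspace. Nonzero dominant vectors of an irreducible root system have positive inner product, so $c(e_i,e_{i^*})>0$ for all $i$.

Put $w_0=\sum_{R_+}\alpha$. Then $w_0(e_i)=w_0(e_{i^*})>0$, and
\[
g^{ii^*}=-c(e_i,e_{i^*})|x_i|^2+\text{terms of smaller $w_0$-degree}.
\]
Let $x\in V$ be large, and let $i$ maximize $|x_i|^{1/w_0(e_i)}$. Then $g(dx_i,d\bar x_i)=g^{ii^*}(x)<0$. By (a), $x\notin B$.

(c) By the claim, $B$ is the closure of a union of components of $V'$. Call a point of $\{\det g=0\}\setminus\{F=0\}$ \emph{ordinary} if the reduced hypersurface is smooth there, with local equation $G$, and $g\,dG\ne0$. The other points have codimension at least two in $V$.

Let $x_0$ be ordinary, and suppose that one side of the hypersurface near $x_0$ lies in $B$. Choose $\eta_0$ with $g(\eta_0,dG)\ne0$. Near $(x_0,\eta_0)$, the trajectories of the polynomial Hamiltonian $g(\eta,\eta)$ cross $G=0$ transversally, and some of them meet $\Psi(M')$. The flow on $M$ only rotates $t$. So by analyticity the projection of such a trajectory stays in $X(M)$, and the other side also lies in $B$.

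Hence $B$ is the closure of a union of components of $V\setminus\{F=0\}$. By Lemma \ref{weights}, Lebesgue measure on each of them forms a Bochner pair with the same operator $\fD_0=-\sum\partial_ig^{ij}\partial_j$. By Lemma \ref{unique}(b) there is only one.
\end{proof}

\subsection{First part of the proof of the Classification Theorem}
Theorem \ref{main}(a) follows from Proposition \ref{domain} and Lemma \ref{weights}.

We next prove that the datum in Theorem \ref{main}(b) is unique. Suppose that two balanced data give the same cometric, after a change of variables that is triangular for $w$. Use the standard coordinates of the first. By the proof of Lemma \ref{galois}, both fields $\cQ$ are generated over $\cK$ by the $\xi$-eigencomponents of the $x_i$. So they are isomorphic over $\cK$, and the isomorphism induces an automorphism $\phi$ of $\Lambda$ which matches the exponents of the two systems.

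Composing with an element of the first Weyl group $W$, we may assume that $w\circ\phi$ is positive on the positive coroots. Comparing leading exponents then gives $\phi=1$. The product of the terms of $X_i$ and $X_{i^*}$ with exponents $e_i$ and $-e_i$ is a constant times $h^{e_i}$. So the two data have the same function \eqref{h}, and hence the same $\Phi$, $\Sigma$ and $m$.

The second Weyl group preserves each Newton polytope $\conv(We_i)$, and hence their Minkowski sum. Modulo $W$, any of its elements fixes the vertex $e_1+\dots+e_d$ of the sum, and therefore fixes each $e_i$. So the second Weyl group is contained in the first. By symmetry they are equal, and the data coincide.

\subsection{Second part of the proof of the Classification Theorem}
Let $(\mu,\fD)$ be a nondegenerate Bochner pair. By Theorems \ref{bispectral} and \ref{recover}, its symbols $X_i$ lie in the algebra $\cA_0$ of a balanced datum and have leading exponents $e_i$. After a triangular change of variables, $g$ is therefore the standard cometric of that datum. By Theorem \ref{bispectral}, $B\subset\supp\mu$. Proposition \ref{domain} now shows that $c\ge0$ on $C$ and $B=\overline\Omega$. It remains to find $\mu$.

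The closed rational form $\theta$ of Lemma \ref{unique} is the sum of a logarithmic form with constant residues and the differential of a rational function $S$. Along a polar divisor $G=0$, its most singular part is a multiple of $dG$. Since $g\theta$ is polynomial, $G$ is conormal. Thus
\[
\theta=dS+\sum a_j\,d\log F_j ,
\]
where $S$ has poles only on $F=0$. The decomposition is unique, so we may take $S$ real.

Near an ordinary point, write $\mu=\varphi\,e^{\int\theta}$. Then \eqref{pearson} says that $g\,d\varphi=0$. So the distribution $\varphi$ is invariant under a vector field transversal to $\det g=0$, and is therefore constant. The remaining points of $\Omega\cap\{\det g=0\}$ have codimension at least two. Hence there is a smooth positive function $\rho$ on $\Omega$, with $d\log\rho=\theta$, such that $\mu\ge\rho1_\Omega\,dx$. By Lemmas \ref{weights} and \ref{unique}(b),
\[
\mu=\rho1_\Omega\,dx,\qquad \rho=e^S\prod F_j^{a_j},
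\]
after absorbing a constant into $S$. The operator is then given by the formula in Theorem \ref{main}(a). We must show that $S$ is constant.

First, $S$ is bounded above on $\Omega$. Otherwise, by curve selection and the \L{}ojasiewicz inequality, $\Omega$ would contain balls of radius $\epsilon^N$, centered on a semialgebraic arc with $\epsilon\to0$, on which $S\ge1/\epsilon$ and $|\prod F_j^{a_j}|\ge\epsilon^N$. Then $\rho$ would not be integrable.

So for every $s\ge0$, Lemma \ref{weights} applies to the density $e^{sS}$. The corresponding operator is $\fD_0-s\nabla S$, where $\nabla S=g\,dS$ is a polynomial vector field which does not raise degrees.

Suppose that $S$ is not constant. After subtracting a constant, the ratio of the leading terms of its numerator and denominator is $ax^\beta$ with $\beta\ne0$. By \eqref{gtop} the leading part of $\nabla S$ is
\[
-ax^\beta\sum_ic(\beta,e_i)x_i\partial_i,
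\]
which is nonzero. So $w(\beta)<0$, and $\nabla S$ strictly lowers degrees.

By Lemma \ref{unique}(b), the diagonal entries of $\fD_0$ are nonzero for $\nu\ne0$. Hence the equations
\[
\int_\Omega(\fD_0-s\nabla S)x^\nu\cdot e^{sS}dx=0
\]
determine the normalized moments of $e^{sS}1_\Omega\,dx$ recursively as polynomials in $s$. These moments are bounded for $s\ge0$, because $\Omega$ is bounded. So they do not depend on $s$, and $S$ is constant after all. This completes the proof of Theorem \ref{main}.\qed

\begin{proof}[Proof of Theorem \ref{structure}]
Parts (a) and (b) follow from Theorems \ref{bispectral} and \ref{recover}. By Lemma \ref{galois} and Proposition \ref{divisors}, $\C[z]^W\subset\cS^W=\C[X,p]$. This algebra is Poisson commutative and contains $H$, which gives (c). The function \eqref{h} is constant exactly when $\Phi$ and $\Sigma$ are empty. So (d) follows from Section \ref{exHO} below and the uniqueness of the datum.
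\end{proof}

\section{Examples}
For given $R$ and $\Phi$, condition (D2) leaves finitely many choices of $\Sigma$ and $m$. The forms in (D3) come in pairs with equal values of $|\ell(\alpha^\vee)|$, so that condition is automatic when all multiplicities are even.

\subsection{The Heckman--Opdam polynomials}\label{exHO}
If $\Phi=\emptyset$, then $\Sigma=\emptyset$ by (D2). By (D1) the simple roots are $z_1,\dots,z_d$, so $\Lambda$ is the weight lattice of $R^\vee$. The standard action is linear and $\cA_0=\C[\Lambda]^W$. The set $B$ is the quotient of a compact torus by $W$, the metric is flat, and $\det g$ is a multiple of the square of the Weyl denominator.

The products of powers of its irreducible factors are the weights of \cite{HO}. A component of $R^\vee$ of type $C_n$ contributes one extra factor, which gives the system $BC_n$. For $d=1$ this is the only balanced datum, and we recover the compact case of Bochner's theorem.

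\subsection{Examples in two variables}
Take $R=\Phi=\{\pm(z_1+z_2)\}$ with coroot $e_1+e_2$, and $\Sigma_+=\{z_1,z_2\}$ with $m=2$. Up to phases,
\[
X_1=t_1+\frac{z_2^2}{(z_1+z_2)^2}\,t_2^{-1},\qquad X_2=X_1^*,\qquad |t_i|=\frac{z_i}{z_1+z_2}\ \text{ on }M.
\]
So $B$ is the unit disk, and we obtain the disk polynomials.

For integers $p>q\ge0$, take
\[
\Phi_+=\{2z_1+(p+q)z_2\},\qquad R_+\setminus\Phi_+=\{z_2\},
\]
with coroots $e_1$ and $2e_2-(p+q)e_1$. Let $\Sigma_+$ be the multiset
\[
\{z_1,\ z_1+qz_2,\ z_1+pz_2,\ z_1+(p+q)z_2\}.
\]
By the norm formula for Jacobi polynomials, this is the datum of the domain $x_2^2<(1-x_1)^p(1+x_1)^q$, $|x_1|<1$, which appears in \cite{O1}. The cases $(1,0)$, $(2,0)$ and $(2,1)$ are the parabolic biangle and the triangle of \cite{Ko}, and the nodal cubic of \cite{BOZ}.

Condition (D3) cannot be dropped. On $\Z^2$ with coordinates $n_1,n_2$, let $R$ be of type $C_2$, let $\Phi=\{\pm2n_1,\pm2n_2\}$, and let $\Sigma$ be the orbit of $2n_1+n_2$ with $m=1$. The chamber $n_2\le n_1\le2n_2$ satisfies (D1) and (D2), but the sum in (D3) equals $6$.

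\subsection{Examples in higher dimensions}
In the following examples $m=2$, and the walls of the chamber form a basis of $\Lambda^*$. So only (D2) has to be checked. In each of them $\Phi\ne\emptyset$, so the polynomials are not those of Heckman and Opdam.

Let $\Lambda=\Z^{2n+1}/\Z(1,\dots,1)$, with coordinates $a_1,\dots,a_{n+1},b_1,\dots,b_n$. Put
\[
R=\Phi=\{a_i-a_j,\ b_i-b_j: i\ne j\},\qquad \Sigma=\{\pm(a_i-b_j)\}.
\]
On the chamber $a_1\ge b_1\ge a_2\ge\dots\ge b_n\ge a_{n+1}$ we have
\[
\sum_{i,j}|a_i-b_j|=\sum_{i<j}(a_i-a_j)+\sum_{i<j}(b_i-b_j),
\]
which is (D2). This gives analogues of the disk polynomials in $2n$ real variables, with Weyl group $S_{n+1}\times S_n$.

Next let $\Lambda=\Z^{2n}$. Let $\Phi$ be the root system $C_n\times D_n$ in the coordinates $a_i$ and $b_j$, and put $R\setminus\Phi=\{\pm b_j\}$ and $\Sigma=\{\pm a_i\pm b_j\}$. On the chamber $a_1\ge b_1\ge\dots\ge a_n\ge b_n\ge0$, both $\sum_{\Sigma_+}\ell$ and $\sum_{\Phi_+}\alpha$ equal
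\[
2\sum_i(n-i+1)a_i+2\sum_j(n-j)b_j .
\]
This gives a second family in $2n$ variables, which for $n=1$ lives on the triangle.

Finally, let $\Lambda\subset\Z^3$ consist of the vectors with even sum. Let $R$ be of type $B_3$, and put
\[
\Phi=\{\pm n_i\},\qquad \Sigma=\{\tfrac12(\pm n_1\pm n_2\pm n_3)\}.
\]
On the chamber $n_1\ge n_2\ge n_3$, $n_2+n_3\ge n_1$, the four positive forms of $\Sigma$ add up to $n_1+n_2+n_3$. This gives a family in three variables with an irreducible Weyl group. So irreducibility of $W$ does not characterize the Heckman--Opdam polynomials.

\end{document}
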